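\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{qs}[thm]{Question}

\newcommand{\Qed}{\hfill\qedsymbol\medskip}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rot}{rot}\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\FF{\mathbb{F}}
\def\cH{\mathcal{H}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}

\begin{document}

\title[Eggbeaters and products of autonomous maps]{Hofer's distance between eggbeaters and products of autonomous Hamiltonian diffeomorphisms on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

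\begin{abstract}
On every compact connected surface with an area form we find an eggbeater map whose iterates move away, at a linear rate in Hofer's metric, from the set of products of $N$ autonomous Hamiltonian diffeomorphisms. This holds for all $N$, while earlier results concern $N=1$. The obstruction is a Hofer-Lipschitz quasimorphism that vanishes on autonomous maps. Along the way we obtain Hofer-Lipschitz Calabi quasimorphisms for all closed surfaces of positive genus.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(\Sigma,\omega)$ is a compact connected symplectic surface, with or without boundary. The time-one maps of Hamiltonians supported in its interior form the group $\Ham(\Sigma)$, which carries Hofer's metric $\dist_H$. An element is \emph{autonomous} if a time-independent Hamiltonian generates it. Write $\Aut^N(\Sigma)$ for the set of products of $N$ autonomous elements, and put
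\[
 \aut_N(\Sigma)=\sup_{\phi\in\Ham(\Sigma)}\dist_H\big(\phi,\Aut^N(\Sigma)\big).
\]

\begin{qs}\label{Q:main}
For which $\Sigma$ and $N$ is $\aut_N(\Sigma)$ infinite?
\end{qs}

For $N=1$, Polterovich and Shelukhin \cite{PS16} conjectured that the answer is infinite for every closed symplectic manifold, and proved it for surfaces of genus at least four. Chor \cite{Cho} added genus two and three. Khanevsky \cite{Kh22} gave a short proof for all surfaces of positive genus, the torus included. Autonomous maps were replaced by maps of bounded entropy in \cite{CM} for genus at least two and in \cite{Gru} for the torus. The sphere was settled recently in \cite{PS26}, by means of Floer theory in its fourth symmetric product.

We know of no earlier result for $N\ge2$. The eggbeaters of \cite{PS16,Kh22} are themselves products of two autonomous maps, so the obstructions used there do not apply. It is known that $\Aut^N(\Sigma)\ne\Ham(\Sigma)$, see \cite{GG,BK,Br,BKS}. Those proofs use quasimorphisms of Gambaudo--Ghys and Polterovich type, and these families are incompatible with Hofer's metric \cite{Kh19}.

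We answer Question~\ref{Q:main} for all surfaces and all $N$.

\begin{thm}\label{T:main}
For every $\Sigma$ there is a homogeneous quasimorphism $\rho:\Ham(\Sigma)\to\RR$ which is Lipschitz in Hofer's metric, vanishes on all autonomous diffeomorphisms, and is non-zero on some $\phi\in\Aut^2(\Sigma)$. Consequently there are $c,C>0$ with
\[
 \dist_H\big(\phi^n,\Aut^N(\Sigma)\big)\ge cn-C(N-1)\qquad\text{for all } n,N\ge1 .
\]
In particular $\aut_N(\Sigma)=\infty$ for every $N$.
\end{thm}

The inequality follows from the first sentence, because $|\rho|$ is at most $N-1$ times the defect on $\Aut^N(\Sigma)$. Both terms have the right order: the distance is at most $n\|\phi\|$, and it is zero for $N\ge2n$.

Hofer-Lipschitz quasimorphisms on the sphere were constructed in \cite{EP03,CHMSS}. For closed surfaces of positive genus none seem to have been known, see \cite{Kh19}. Py \cite{Py} constructed Calabi quasimorphisms on these surfaces by other methods, and link spectral invariants fail to be quasimorphisms there \cite{MT}. So we first have to prove the following.

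\begin{thm}\label{T:calabi}
If $\Sigma$ is closed and has positive genus, then $\Ham(\Sigma)$ admits a Hofer-Lipschitz homogeneous quasimorphism which restricts to the Calabi homomorphism $\phi_H\mapsto\int_0^1\!\int H_t\,\omega\,dt$ on every embedded disk.
\end{thm}

All our quasimorphisms come from symmetric products in which the diagonal has a weight $\eta>0$, as in \cite{CHMSS}; see also \cite{PS23}. In genus $g\ge2$ we observe that the quantum homology of the $(2g-2)$-nd symmetric product has a field summand. For the torus we lift to a long cylinder, close it up to a sphere, and let the length tend to infinity. In each case we obtain a family of quasimorphisms whose values on autonomous maps satisfy linear relations. We then show that the derivative of the quasimorphism in the weight is a rotation number of the linearized flow. For an eggbeater this rotation number is under control, and it violates the relations. On the sphere, linear combinations of link quasimorphisms were considered before in \cite{ST}; see also \cite{BFPS}.

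\section{Recollection from Hofer geometry and spectral invariants}

Our sign convention is $\omega(X_H,\cdot)=-dH$, so convex Hamiltonians on the plane turn counterclockwise. The flow of $H$ is $\phi^t_H$, its time-one map is $\phi_H$, and $H\#G$ generates $\phi_H^t\phi_G^t$. The Hofer norm $\|\phi\|$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all $H$ with $\phi_H=\phi$, and $\dist_H(\phi,\psi)=\|\phi\psi^{-1}\|$. The notation $O(a)$ always means a quantity bounded by a \emph{universal} multiple of $a$.

A homogeneous quasimorphism is conjugation invariant and additive on commuting elements. It descends to the quotient by any normal subgroup on which it vanishes. If it is bounded by $C\|\cdot\|$, then it is $C$-Lipschitz, since $\dist_H(\phi^n,\psi^n)\le n\dist_H(\phi,\psi)$.

Let $(X,\Omega)$ be a closed symplectic manifold of dimension $2k$. Assume that the spherical classes in $H_2(X;\RR)$ are the integer multiples of a class $\ell$ with $\Omega(\ell)>0$ and $c_1(\ell)\ge2$. Its quantum homology is $QH=H_*(X;\CC)[q^{\pm1}]$, where $q$ records $\ell$. Let $e\in QH_{2k}$ be an idempotent which generates a field summand. We need two instances: $e=[X]$ for $X=\CC P^k$, and non-zero idempotents with $e*QH=\CC[q^{\pm1}]e$.

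The action of a $1$-periodic orbit $\gamma$ with a capping disk $w$ is $\int_0^1\cH_t(\gamma(t))\,dt-\int_w\Omega$. The spectral invariant $c(\cH)=c(e,\cH)$ has the following properties \cite{Oh,EP03,EP08}.
\begin{enumerate}
\item[(S1)] $c(\cG)-c(\cH)\le\int_0^1\max(\cG_t-\cH_t)\,dt$.
\item[(S2)] $c(\cH)$ depends only on the homotopy class of the flow with fixed ends and on the mean value of $\cH$. It is invariant under symplectomorphisms that preserve $e$.
\item[(S3)] There is a constant $D$ with $0\le c(\cH)+c(\cG)-c(\cH\#\cG)\le D$. For $\CC P^k$ one can take $D=\Omega(\ell)$.
\item[(S4)] $c(\cH)$ is the action of a capped orbit whose mean index lies in $[-2k,2k]$.
\end{enumerate}
For autonomous $V$ put $\zeta(V)=\lim_{t\to\infty}c(tV)/t$. Then $\zeta(V)\le c(V)\le\zeta(V)+D$. The functional $\zeta$ is monotone, satisfies $\zeta(1)=1$, and is linear on Poisson commuting functions \cite{EP06}. A compact set $K$ is \emph{superheavy} \cite{EP09} if $\min_KV\le\zeta(V)\le\max_KV$ for all $V$.

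\begin{lem}\label{L:compare}
If $K$ is superheavy, then
\begin{gather*}
 \int_0^1\min_K\cG_t\,dt\le c(\cG)\le\int_0^1\max_K\cG_t\,dt+D,\\
 c(\cG)-c(\cH)\le\int_0^1\max_{\phi^t_{\cH}(K)}(\cG_t-\cH_t)\,dt+D .
\end{gather*}
\end{lem}

Proof:
there is a continuous $V\ge0$, vanishing on $K$, with $\min_K\cG_t-V\le\cG_t\le\max_K\cG_t+V$. Since $\zeta(\pm V)=0$, the first line follows from (S1). For the second, write $\cG=\cH\#\big((\cG_t-\cH_t)\circ\phi^t_{\cH}\big)$ and use (S3).
\Qed

The next lemma is the familiar slope bound for bifurcation diagrams (compare \cite{HLS}), except that the symplectic form also varies.

\begin{lem}\label{L:slope}
Let $\Omega_\eps$ and $\cG^\eps$, $0\le\eps\le\eps_0$, be smooth families of forms as above and of Hamiltonians, with spectral invariants $c_\eps$. Suppose that for every $\eps$, every capped orbit with mean index in $[-2k,2k]$ satisfies
\begin{equation}\label{E:slope}
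 \int_0^1\partial_\eps\cG^\eps_t(\gamma(t))\,dt-\int_w\partial_\eps\Omega_\eps\ge E .
\end{equation}
Then $c_{\eps_0}(\cG^{\eps_0})-c_0(\cG^0)\ge E\eps_0$.
\end{lem}

Proof:
consider first a parameter at which the Hamiltonian is non-degenerate, and fix regular Floer data there. By monotonicity each degree contains finitely many capped orbits, so energies are uniformly bounded. Hence the orbits, the rigid Floer cylinders and the rigid PSS disks persist for nearby parameters, and no new ones appear. The Floer complex and the cycle representing $e$ are therefore locally constant. So $c_\eps(\cG^\eps)$ is locally a minimax of finitely many smooth action functions, and their derivatives are given by the left side of \eqref{E:slope}. Since (S1) is uniform in the form, approximation by non-degenerate Hamiltonians shows that $c_\eps(\cG^\eps)$ is continuous at every $\eps$.

A small generic perturbation makes the family non-degenerate for all but finitely many $\eps$. By compactness it preserves \eqref{E:slope} up to an arbitrarily small error. Now integrate.
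\Qed

\section{Quasimorphisms from symmetric products}

In this section $(S,\omega)$ is a closed surface of area $A$ and genus $g$. Either $g=0$ and $k\ge2$ is arbitrary, or $g\ge3$ and $k=2g-2$.

\subsection{Symplectic forms}

A complex structure on $S$ makes $X=\Sym^kS$ a projective manifold. Let $\Delta$ be the big diagonal, $Y=X\setminus\Delta$ the configuration space, and $Z_p$ the divisor of configurations containing $p\in S$. A hat denotes summation over the points of a configuration. Thus $\widehat\omega$ is a symplectic form on $Y$, and the flow of $\widehat H$ moves each point by $\phi_H^t$.

By \cite{Mac}, $H^2(X;\RR)$ is spanned by $[Z_p]$ and by classes pulled back from the Jacobian. So the spherical classes are the multiples of a line $\ell$ in a linear system, and
\[
 Z_p\cdot\ell=1,\qquad c_1(\ell)=k-g+1,\qquad\Delta\cdot\ell=2(k+g-1).
\]
Call a weight $\eta>0$ \emph{admissible} if $g=0$ or if $2\eta(k-1)(g-1)<A$. Then the class $A[Z_p]+\eta[\Delta]$ is K\"ahler for every complex structure. Indeed, $Z_p$ is ample. For $g\ge3$, the diagonal of $S\times S$ plus $g-1$ fibers of each projection is effective and has zero intersection with the diagonal, so it is nef. Summing over pairs of factors of $S^k$ shows that $\Delta+2(k-1)(g-1)Z_p$ is nef.

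Fix an admissible $\eta$. A K\"ahler form $\Omega$ on $X$, for any complex structure on $S$, is \emph{adapted} to a compact set $C\subset Y$ if $\Omega=\widehat\omega$ on a neighborhood of $C$ and
\begin{equation}\label{E:periods}
 \int_w\Omega=\int_w\widehat\omega+\eta\,(w\cdot\Delta)
\end{equation}
for every $2$-chain $w$ with boundary in this neighborhood. Here $\int_w\widehat\omega$ is the total area swept out by the $k$ points. Such forms are versions of those in \cite{Per,CHMSS}.

\begin{lem}\label{L:forms}
Adapted forms exist for every complex structure. Any two forms adapted to $C$ are related by a symplectomorphism which is the identity near $C$ and on homology.
\end{lem}

Proof:
the form $\widehat\omega$ extends to a positive current in the class $A[Z_p]$ with continuous local potentials. Write $\widehat\omega+\eta[\Delta]=\Omega_0+dd^c\psi$ with $\Omega_0$ K\"ahler. The function $\psi$ is smooth on $Y$ and tends to $-\infty$ at $\Delta$. Replacing it by a regularized maximum of $\psi$ and a very negative constant gives an adapted form.

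Given two adapted forms, join their complex structures by a path. The symmetric products form a smooth bundle over the interval. Trivialize it by maps that are the identity near $C$. The construction above is smooth in the parameter and adaptedness is a convex condition, so the two forms are joined by a path of adapted forms. By \eqref{E:periods}, the derivative of this path has a primitive vanishing near $C$. Moser's argument finishes the proof.
\Qed

So, once $e$ is specified, it makes sense to call a compact set $K\subset Y$ superheavy without naming a form adapted to it.

\subsection{Superheavy sets}

Let $g=0$, so that $X=\CC P^k$ and $e=[X]$. Suppose $0<s<\lambda$ and $A=2\lambda+(k-1)s$. Take $k$ parallel circles that cut the sphere into two disks of area $\lambda$ and $k-1$ annuli of area $s$, and let $K$ be the torus of configurations with one point on each circle. Put $\eta=(\lambda-s)/2$. It is proved in \cite[\S\S4--7]{CHMSS} that $K$ is monotone for the periods \eqref{E:periods}, and that its disk potential has a critical point, so that its Floer homology is non-zero. Therefore $K$ is superheavy \cite{EP09,FOOO}. In this case
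\[
 D=\Omega(\ell)=(k+1)\lambda .
\]

Now let $g\ge3$ and $k=2g-2$. The quantum homology of symmetric products was computed in \cite{BT}. We give a direct proof of the part we need. That one field summand is enough for (S3) is an observation of McDuff, see \cite{EP08}.

\begin{prop}\label{P:field}
There is a non-zero idempotent $e\in QH_{2k}$, independent of the complex structure, with $e*QH=\CC[q^{\pm1}]e$.
\end{prop}

Proof:
consider the Abel--Jacobi map $X\to\mathrm{Pic}^k(S)$. The fiber over the canonical class is $\PP\cong\CC P^{g-1}$. Every other fiber $\FF$ is a $\CC P^{g-2}$ with trivial normal bundle. Holomorphic spheres lie in fibers. By Gromov compactness, a quantum product with a cycle in a fiber comes from the homology of that fiber, and it vanishes if the second factor avoids the fiber.

Let $I$ and $I_0$ be the $\CC[q^{\pm1}]$-spans of $H_*(\PP)$ and $H_*(\FF)$. By what was just said, they are ideals and $I*I_0=0$. We may take $\FF$ inside a tubular neighborhood of $\PP$, and $Z_p$ restricts to the hyperplane class on both. So $[\FF]$ is the class of a hyperplane in $\PP$, and $I=I_0\oplus\CC[q^{\pm1}][\PP]$.

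The normal bundle of $\PP$ is the kernel of a surjection $\mathcal O^g\to\mathcal O(1)$, whence $\PP\cdot\PP=(-1)^{g-1}$. Each power of $q$ raises the homological degree of a coefficient by $2g-2$. Comparing degrees, we get
\[
 [\PP]*[\PP]=(-1)^{g-1}[pt]+aq[\PP],\qquad[Z_p]*[\PP]=[\FF],\qquad[Z_p]*[pt]=q[\FF]
\]
for some number $a$. The last coefficient counts the unique, regular, line through two points of $\FF$. Associativity gives
\[
 0=[\FF]*[\PP]=[Z_p]*[\PP]*[\PP]=\big((-1)^{g-1}+a\big)q[\FF],
\]
so $a=(-1)^g$. Put $e=q^{-2}[\PP]*[\PP]$. Since $[\PP]*[pt]=0$, we have $[\PP]*e=aq\,e$, and hence $e*e=e$. Finally, $[\PP]*QH\subset I$ and $[\PP]*I\subset\CC[q^{\pm1}]e$.
\Qed

\begin{prop}\label{P:pants}
Let $P_1,\dots,P_k\subset S$ be disjoint compact pairs of pants whose complement consists of annuli with non-separating cores. The set $K$ of configurations with one point in each $P_i$ is superheavy.
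\end{prop}

Proof:
every edge of the dual trivalent graph lies on a cycle. So the graph carries an integer $1$-cycle that is non-zero on each edge. Orient the edges so that its coefficients are positive. Take flat cylinders of height $1$ with these circumferences, and glue them along figure eights as the graph prescribes. Transporting the result to $S$, we obtain a complex structure and a holomorphic $1$-form $\alpha$ with $k$ simple zeros. We have $\operatorname{Im}\alpha=dy$ for a function $y:S\to\RR/\ZZ$, and we may arrange that each $P_i$ is a neighborhood of one singular leaf and is a union of leaves. By Lemma~\ref{L:forms} we can use this complex structure.

The holomorphic form $\widehat\alpha$ on $X$ vanishes at a divisor exactly when $\alpha$ vanishes on that divisor. So its only zero is $z=\operatorname{div}\alpha$. Up to sign, the Hamiltonian vector field of $\widehat y:X\to\RR/\ZZ$ is the metric dual of $\operatorname{Re}\widehat\alpha$, and the gradient of $\widehat y$ is the symplectic dual of $\operatorname{Re}\widehat\alpha$. In particular the gradient flow is symplectic.

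We claim that some level set of $\widehat y$ is superheavy. There is a probability measure $m$ on the circle with $\zeta(u\circ\widehat y)=\int u\,dm$ for all $u$. The closed form $\operatorname{Re}\widehat\alpha$ has non-zero integral over every non-constant orbit of $u\circ\widehat y$. So contractible orbits are constant, and they lie at $z$ or over critical points of $u$. The linearized flow there has real eigenvalues, so the constant capping has mean index zero. By (S4), $c(t\,u\circ\widehat y)$ stays within a bounded distance of $t$ times the set of critical values of $u\circ\widehat y$. Thus for a Morse function $u$ with two critical points,
\[
 \textstyle\int u\,dm\in\{\min u,\ \max u,\ u(\widehat y(z))\}.
\]
If $m$ were not a point mass, only the third value could occur. These $u$ form an open set, so $m$ would be the point mass at $\widehat y(z)$ after all. Hence $m$ is a point mass at some $y_1$, and $\{\widehat y=y_1\}$ is superheavy.

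Choose functions $0\le\chi_i\le1$ supported in the interior of $P_i$, constant on leaves, and equal to $1$ on the singular leaf. Then $\Xi=\prod_i\widehat\chi_i$ is supported in $K$, takes values in $[0,1]$, satisfies $\Xi(z)=1$, and Poisson commutes with $\widehat y$. On functions of $(\widehat y,\Xi)$, the functional $\zeta$ is given by a probability measure supported in $\{y_1\}\times[0,1]$. Consider a fiber of $(\widehat y,\Xi)$ over this segment which does not contain $z$. The gradient flow of $\widehat y$ moves it, together with a neighborhood, off the superheavy set $\{\widehat y=y_1\}$. By (S2), $\zeta$ vanishes on functions supported in this neighborhood. So the measure is concentrated at $(\widehat y(z),1)$, and $\zeta(\Xi)=1$.

Any $V$ is bounded above by $\max_KV+C(1-\Xi)$ for large $C$. Hence $\zeta(V)\le\max_KV$, and the same bound for $-V$ completes the proof.
\Qed

\subsection{The quasimorphisms}

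Fix $(S,\omega,k,\eta)$ as in one of the two cases above, so that superheavy compact sets $K\subset Y$ exist. A \emph{model} of a Hamiltonian $H$ on $S$ is a form adapted to the track $\bigcup_t\phi^t_{\widehat H}(K)$, together with a Hamiltonian $\cH$ on $X$ that equals $\widehat H$ near this track.

\begin{prop}\label{P:mu}
There is a function $\mu$ of Hamiltonians on $S$ with the following properties.
\begin{enumerate}
\item[(i)] $\mu(H)=c(\cH)+O(D)$ for every model of $H$.
\item[(ii)] $\bar\mu(\phi_H)=\mu(H)-\frac kA\int_0^1\!\int_SH_t\,\omega\,dt$ is a well-defined homogeneous quasimorphism on $\Ham(S)$ with defect $O(D)$.
\item[(iii)] $\mu(G)-\mu(H)\le k\int_0^1\max(G_t-H_t)\,dt$. In particular $\bar\mu$ is $k$-Lipschitz.
\item[(iv)] $\int_0^1\min_K\widehat H_t\,dt\le\mu(H)\le\int_0^1\max_K\widehat H_t\,dt$ for every superheavy $K\subset Y$.
\end{enumerate}
\end{prop}

Proof:
compare two models of $H$ with a third one that agrees with $\widehat\omega$ and $\widehat H$ near both tracks. Lemmas~\ref{L:forms} and~\ref{L:compare} show that the number $\sigma(H)=c(\cH)$ is well defined up to $O(D)$. If $\cH$ and $\cG$ agree with $\widehat H$ and $\widehat G$ on a large enough compact set, then $\cH\#\cG$ is a model of $H\#G$. So $\sigma$ is additive up to $O(D)$ by (S3). By Lemma~\ref{L:compare} it satisfies (iii) and (iv) up to $O(D)$.

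Let $H^s$, $s\in[0,1]$, be Hamiltonians of mean zero with a common time-one map. Take models $\cH^s=\chi\widehat H^s$ with one cutoff $\chi$. The path $s\mapsto\phi_{\cH^s}$ is generated by the functions $\mathcal F_s$ defined by
\[
 \mathcal F_s\circ\phi_{\cH^s}=\int_0^1\partial_s\cH^s_t\circ\phi^t_{\cH^s}\,dt .
\]
The same formula on $S$ gives a function of mean zero that generates a constant path, so that function is zero. Hence $\mathcal F_s$ vanishes on the superheavy set $\phi_{\cH^0}(K)$, and $c(\mathcal F)=O(D)$. By (S2) and (S3), $\sigma(H^1)=\sigma(H^0)+O(D)$.

Put $\mu(H)=\lim\sigma(H^{(n)})/n$, where $H^{(n)}$ is the $n$-fold concatenation of $H$. This gives (i), (iii), (iv) and a homogeneous quasimorphism on the universal cover of $\Ham(S)$. It descends because $\pi_1\Ham(S)$ is finite \cite[\S7.2]{Pol}.
\Qed

On the sphere we write $\mu_{\lambda,s}$ for this function. It is a Hamiltonian version of the link quasimorphisms of \cite{CHMSS}. By (iv), its value on a function of the height is the sum of the values on the $k$ circles.

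\section{Eggbeaters and autonomous maps}

\subsection{Changing the weight of the diagonal}

Let $\xi$ be a vector field on $S$ with finitely many zeros. Surround them by disjoint closed disks, and let $S^\circ$ be the complement of the disks. Let $\tau$ be a $2$-form supported inside the disks whose integral over each disk is the index of the zero. Fix a sign $\kappa=\pm1$ and consider
\[
 \omega_\eps=\omega+2\kappa\eps\tau,\qquad\eta_\eps=\eta+\kappa\eps,\qquad0\le\eps\le\eps_0 .
\]
We assume that these are area forms and admissible weights.

For a trajectory in $S^\circ$, let $\rot$ be the number of half-turns by which the linearized flow turns a tangent line counterclockwise relative to $\xi$. For a trajectory of configurations in $S^\circ$, let $\rot$ be the Maslov index of a transported Lagrangian subspace relative to the distribution spanned by $\xi$ at the $k$ points. Up to $O(k)$, this number is independent of choices and additive under concatenations and products. For the flow of $\widehat H$ it is the sum over the $k$ points.

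Let $U$ be a relatively compact open set of configurations in $S^\circ$. Suppose it contains a set $K$ that is superheavy for all $\eps$, and let $\mu_\eps$ be the function given by Proposition~\ref{P:mu}. Choose a smooth $v:X\to[0,1]$ that is $0$ on $K$ and $1$ outside a compact subset of $U$. By compactness there is a constant $C_v$ such that $|\rot|\le C_v\theta+O(k)$ along the flow of $v$ for time $\theta\ge0$. If this flow preserves the distribution of $\xi$, we can take $C_v=0$.

\begin{prop}\label{P:variation}
Assume $2C_v\eps_0\le1$. Let $H^\eps=H+\eps H'$ be supported in $S^\circ$. Suppose that for all $\eps$, every trajectory $\gamma:[0,1]\to Y$ of $\widehat H^\eps$ with both ends in $U$ satisfies
\[
 \kappa\rot(\gamma)+\int_0^1\widehat{H'_t}(\gamma(t))\,dt\ge E .
\]
Then $\mu_{\eps_0}(H^{\eps_0})-\mu_0(H)\ge\eps_0E-O(k\eps_0+D)$, where $D$ is the larger of the constants for $\eps=0$ and $\eps=\eps_0$.
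\end{prop}

Proof:
let $C$ be a compact set of configurations in $S^\circ$ whose interior contains the tracks of $\overline U$ for all $\eps$. Interpolate linearly between forms adapted to $C$ for $\eps=0$ and $\eps=\eps_0$, with the same complex structure. The resulting forms $\Omega_\eps$ do not depend on $\eps$ on $C$. Take models $\cH^\eps=\chi\widehat H^\eps$, with $\chi$ supported in $C$ and equal to $1$ near those tracks.

The square of $\xi(p_1)\wedge\dots\wedge\xi(p_k)$ defines a section of $(\det TX)^{\otimes2}$. Its zero cycle is $\Delta+2\sum_p\operatorname{ind}_p(\xi)Z_p$, because the Jacobian of $S^k\to X$ is locally a Vandermonde determinant. If $w$ is a disk with boundary in $C$, or a sphere, then \eqref{E:periods} shows that $\kappa\int_w\partial_\eps\Omega_\eps$ is the number of zeros of this section on $w$. For a capped orbit in $C$, the same number is the mean index minus $\rot$, up to $O(k)$. So for mean index in $[-2k,2k]$,
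\begin{equation}\label{E:index}
 -\int_w\partial_\eps\Omega_\eps=\kappa\rot+O(k).
\end{equation}
All the flows below are trivial outside $C$, and there \eqref{E:index} holds with $\rot=0$.

Choose a smooth non-decreasing function $u$ with $u=0$ on $(-\infty,\frac12]$ and $u'\ge1$ on $[1,\infty)$. For a large number $T$ put
\[
 V^\eps=T\,u\Big(v+\frac{\eps}{2\eps_0}\Big),
\]
and let $\cG^\eps$ be $\cH^\eps$ followed by $V^\eps$. Since $V^\eps$ vanishes on $K$, we have $c_\eps(\cG^\eps)=\mu_\eps(H^\eps)+O(D)$ at both ends of the interval, whatever $T$ is.

We check \eqref{E:slope} for $\cG^\eps$ using \eqref{E:index}. The flow of $V^\eps$ preserves $U$, so the two points where an orbit changes Hamiltonian are both in $U$ or both outside it.

Suppose they are in $U$. The first part of the orbit contributes at least $E$. The second part follows the flow of $v$ for the time $\theta=Tu'\ge0$. Its linearization differs from that of the flow of $v$ by a path of transvections, and such a path has Maslov index $O(1)$. So it contributes at least $\theta/(2\eps_0)-C_v\theta-O(k)\ge-O(k)$.

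Suppose they are outside $U$. The second part is then stationary and contributes at least $T/(2\eps_0)$. The contribution of the first part is bounded independently of $T$.

For large $T$ the left side of \eqref{E:slope} is therefore always at least $E-O(k)$, and Lemma~\ref{L:slope} applies.
\Qed

\subsection{An eggbeater map}

As in \cite{Kh22}, we compose a horizontal and a vertical shear of $\TT=\RR^2/\ZZ^2$, with the form $dx\wedge dy$. Fix $0<\delta\le\frac18$. Choose a smooth function $b:\RR/\ZZ\to[0,1+\delta]$, supported within distance $\delta$ of $\frac12$, such that $b\ge1$ near $\frac12$ and $b''\ge0$ wherever $b<1$. Choose a smooth $h_0:\RR/\ZZ\to[0,1]$ which equals $t^2$, $|t|<\frac12$, wherever $b<1$. For $B\ge0$ put
\[
 h_B=h_0+Bb,\qquad F_B(x,y)=h_B(y),\qquad G_B(x,y)=h_B(x).
\]
Let $H_B$ be $F_B$ followed by $G_B$. It generates a product of two autonomous maps.

\begin{lem}\label{L:rot}
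Along every trajectory of $H_B^{(n)}$, with $\rot$ measured relative to $\partial_x$,
\[
 \rot\le n+O(1)\qquad\text{and}\qquad\rot+\int\partial_BH_B^{(n)}\,dt\ge n-O(1).
\]
\end{lem}

Proof:
parametrize the universal cover of the circle of lines by the angle divided by $\pi$. The linearized flow consists of $2n$ shears, alternately
\[
 \begin{pmatrix}1&-h_B''(y)\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\h_B''(x)&1\end{pmatrix}.
\]
They act by increasing maps. The first kind fixes $\ZZ$ and the second fixes $\frac12+\ZZ$, which gives the upper bound.

Call a shear good if $b<1$ at its argument, so that $h_B''\ge2$, and bad otherwise. A good shear of the first kind moves $\frac14$ to at least $\frac34$, and a bad one moves it to at least $-\frac14$. A good shear of the second kind moves $\frac34$ to at least $\frac54$, and a bad one moves it to at least $\frac14$. So the line $\frac14$ advances by at least $n$ minus the number of bad shears. Each bad shear contributes at least $1$ to the integral, and each good one contributes at least $0$.
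\Qed

\subsection{Surfaces of positive genus different from the torus}

First let $\Sigma$ be closed with Euler characteristic $\chi<0$. Let $\pi:S\to\Sigma$ be the cover with deck group $H_1(\Sigma;\ZZ/2)$, and let $d$ be its degree. Then $S$ has genus $g\ge3$ and $k=2g-2=d|\chi|$. For admissible $\eta$ put
\[
 \mu_\eta(H)=\mu(H\circ\pi)/d .
\]

Every non-contractible simple closed curve in $\Sigma$ has non-separating lifts. For a non-separating curve this is clear from homology. For a separating one, the dual graph of the preimage is complete bipartite with at least four vertices on each side.

A system of disjoint, pairwise non-isotopic, non-separating curves in $S$ extends to a pants decomposition by non-separating curves. Indeed, a piece of positive genus contains a non-separating curve. A planar piece with at least four boundary circles has two of them on the same component of its complement, and we cut it by an essential curve that separates these two. Proposition~\ref{P:pants} now gives the following.

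\begin{enumerate}
\item[$(*)$] Let $R_i\subset\Sigma$ be disjoint compact connected subsurfaces of negative Euler characteristic whose complement consists of annuli. Then there is a superheavy product of pants in $S$ with exactly $d|\chi(R_i)|$ factors over each $R_i$.
\end{enumerate}

If $H$ is supported in a disk, we can choose the $R_i$ away from it, and (iv) gives $\mu_\eta(H)=0$. So a multiple of the quasimorphism defined by $\mu_\eta$ proves Theorem~\ref{T:calabi} for $\Sigma$.

Let $H$ be a Morse function with distinct critical values. Removing the trees from its Reeb graph leaves $|\chi|$ trivalent vertices $p$. Apply $(*)$ to thin neighborhoods of the corresponding figure eights. By (iv),
\[
 \mu_\eta(H)=\sum_pH(p).
\]
This is the formula that Py \cite{Py} found for his quasimorphism. It does not involve $\eta$. By (iii), the Hofer-Lipschitz quasimorphism
\[
 \rho=\mu_\eta-\mu_{\eta'}
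\]
vanishes on all autonomous maps. It remains to find weights for which it is non-zero.

Near the origin of $\TT$ use the symplectic polar coordinates $(I,\theta)$, where $x+iy=\sqrt{2I}e^{i\theta}$. Attach the collar $-1\le I\le0$ to $W=\TT\setminus\{0\}$. The result $W^+$ is a one-holed torus. Near $I=0$ we have $F_B=2I\sin^2\theta$ and $G_B=2I\cos^2\theta$. These formulas extend smoothly to the collar, where we cut them off.

Embed $W^+$ in $\Sigma$ and extend its area form to a form $\omega$ on $\Sigma$. Extend $F_B$ and $G_B$ by zero. Choose a vector field $\xi$ on $\Sigma$ which is homotopic to $\partial_x$ on $W$ and has a single zero, located in a small disk next to $W^+$. Put $\omega_a=\omega+a\tau_0$, where $\tau_0\ge0$ is supported in this disk and has integral $1$. Fix $a_0$ so large that $W^+$ occupies less than half of the area for $a\ge a_0$. Fix $\eta_0$ such that all weights up to $2\eta_0$ are admissible for all $a\ge a_0$. Let $M(a,\eta,B)$ be the value $\mu_\eta(H_B)$ for the form $\omega_a$.

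Apply $(*)$ to a one-holed torus $R_1\subset W$ and to a subsurface $R_2$ that avoids $W^+$ and the small disk. We get a superheavy set $K$. Let $U$ be a slightly larger product of open pants. Each configuration in $U$ has $d$ points over a fixed compact part of $W$, and its other points do not move. We make three observations.

First, $M\ge0$ by (iv), because $H_B\ge0$ on $R_1\cup R_2$.

Second, for fixed $a$ and $\eta$, the value $M$ is bounded above independently of $B$. Indeed, $F_B$ vanishes on $\{I=0\}\cup\{y=0\}$, which is the spine of a pair of pants. So $\mu_\eta(F_B)=0$ by $(*)$ and (iv). Likewise $\mu_\eta(G_B)=0$, and (ii) gives the bound.

Third, fix $0<\eps\le\eta_0$ with $2C_v\eps\le1$; this condition does not involve $a$ or $B$. The angle between $\xi$ and $\partial_x$ is a continuous real function on $W$, so it is bounded at the ends of the trajectories in Proposition~\ref{P:variation}. By Lemma~\ref{L:rot}, that proposition applies to the lift of $H_B^{(n)}$ with $\kappa=1$ and $E=dn-\mathrm{const}$. Divide by $dn$ and let $n\to\infty$. Since the zero of $\xi$ has index $-|\chi|$, we get
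\begin{equation}\label{E:step}
 M(a,\eta_0+\eps,B+\eps)\ge M(a+2|\chi|\eps,\eta_0,B)+\eps\qquad(a\ge a_0,\ B\ge0).
\end{equation}

Suppose that $M(a,\eta_0+\eps,B)=M(a,\eta_0,B)$ for all $a\ge a_0$ and $B\ge0$. Iterating \eqref{E:step} $j$ times gives
\[
 M(a_0,\eta_0,j\eps)\ge M(a_0+2|\chi|j\eps,\eta_0,0)+j\eps\ge j\eps .
\]
This contradicts the second observation. So $\rho(\phi_{H_B})\ne0$ for the weights $\eta_0+\eps$ and $\eta_0$ and for some $a$ and $B$. By Moser's theorem, every area form on $\Sigma$ is diffeomorphic to a multiple of this $\omega_a$. Theorem~\ref{T:main} follows for closed surfaces of genus at least two.

Now let $\Sigma$ have positive genus and non-empty boundary. Embed it in a closed surface $\Sigma'$ of genus at least two and of twice the area. The set $W^+$ occupies less than half of the area, so by Moser's theorem we can place it in the interior of $\Sigma$. Extension by the identity is a Lipschitz homomorphism $\Ham(\Sigma)\to\Ham(\Sigma')$ that preserves autonomous maps. The restriction of $\rho$ is the required quasimorphism.

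\subsection{A torus}

Take integers $m\ge2$, $r\ge0$ and a number $\lambda\ge2$. Close up the cylinder $\RR/\ZZ\times[-r,m+r]$ by two disks of area $\lambda$. On the resulting sphere, the $k=m+2r+1$ circles at integer heights define $\mu_{\lambda,1}$, with weight $\eta=(\lambda-1)/2$. Choices with the same value of $r+\lambda$ give the same sphere $S_m$.

Let $\chi_m(y)$ be a cutoff function supported in $(0,m)$ and equal to $1$ on $[1,m-1]$, whose shape at the two ends does not depend on $m$. For a Hamiltonian $H$ on $\TT$, regard $\chi_mH$ as a Hamiltonian on $S_m$. All limits in $m$ are taken along a fixed non-principal ultrafilter. Put
\[
 M(\lambda,B)=\lim_m\frac{\mu_{\lambda,1}(\chi_mH_B)}m .
\]
We omit $r$ from the notation, since the next bounds hold for every fixed $r$.

\begin{lem}\label{L:values}
There is a universal constant $C_0$ such that, with $\eta=(\lambda-1)/2$,
\[
 M(\lambda,\eta)\ge\eta-\tfrac12,\qquad M(\lambda,B)\le(1+\delta)B+1,\qquad M(\lambda,B)\le\eta+4\delta B+C_0 .
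\]
\end{lem}

Proof:
on the circles, $F_B=0$ and $0\le G_B\le1+(1+\delta)B$. By (iv) this gives the second bound, and also $M\ge0$.

Extend $\xi=\partial_x$ to the sphere with one zero of index $1$ in each polar disk. The deformation in Proposition~\ref{P:variation} then replaces $\lambda$ by $\lambda+2\kappa\eps$ and keeps the circles, so their torus stays superheavy. Let $U$ be a product of thin annuli around the circles. Take $v$ to be a function of the heights of the points, so that $C_v=0$.

Fix $n$ and apply the proposition to $(\chi_mH_B)^{(n)}$. The number of points of a configuration in $U$ that start outside the band $0\le y\le m$, or reach the region where $\chi_m\ne1$, is bounded as $m\to\infty$. So is their contribution to $E$. Lemma~\ref{L:rot} applies to all the other points. The error term is $O(k\lambda)$ for the larger value of $\lambda$. Divide by $mn$, let $m\to\infty$, and then let $n\to\infty$. Taking $\kappa=1$ with $B$ increasing at unit speed, and then $\kappa=-1$ with $B$ fixed, we obtain
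\[
 M(\lambda,\eta)\ge M(2,\tfrac12)+\eta-\tfrac12,\qquad M(\lambda,B)\le M(2,B)+\eta-\tfrac12 .
\]
The first bound follows.

For the third, note that $\mu_{2,1}(\chi_mF_B)=0$. The function $\chi_m(y)b(x)$ is at most $2$ and is supported in a disk of area at most $2\delta m$. After a Hamiltonian isotopy this disk meets at most $2\delta m+1$ circles. By (iii) and (iv), $\mu_{2,1}(\chi_mG_B)\le k+2B(2\delta m+1)$. The defect for $\lambda=2$ is $O(k)$. Hence $M(2,B)\le4\delta B+O(1)$.
\Qed

Fix an integer $\Lambda\ge2$ and the spheres $S_m$ with $r+\lambda=\Lambda$. A \emph{truncation} of $\phi\in\Ham(\TT)$ is a sequence $\phi_m\in\Ham(S_m)$, defined for large $m$, with two properties. For some $R$, the map $\phi_m$ equals the Hamiltonian lift of $\phi$ to the cylinder on $R\le y\le m-R$. On the two remaining disks it does not depend on $m$, in the coordinates $y$ and $y-m$ respectively. For example, $\phi_{\chi_mH}$ is a truncation of $\phi_H$. Truncations form a group that maps onto $\Ham(\TT)$. For an integer $2\le\lambda\le\Lambda$ put
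\[
 \nu_\lambda\big((\phi_m)\big)=\lim_m\frac{\bar\mu_{\lambda,1}(\phi_m)}m .
\]
The defect of $\bar\mu_{\lambda,1}$ is $O(k\lambda)$ and $k/m\to1$. So $\nu_\lambda$ is a homogeneous quasimorphism. The limit is finite, since this is so for $\phi_{\chi_mH}$ by (iii) and for truncations of the identity by the next argument.

A truncation of the identity is a product of two fixed maps supported in polar disks of fixed area. These are generated by fixed Hamiltonians supported in the same disks, so $\bar\mu_{\lambda,1}(\phi_m)$ is bounded by (iv). Therefore $\nu_\lambda$ descends to $\Ham(\TT)$. It is $1$-Lipschitz by (iii).

Let $H$ be supported in a disk of $\TT$. Truncate it by keeping those lifts of the disk that lie in the band $0\le y\le m$. They are disjoint, and each has area less than $1$, so each can be moved off the circles. Hence $\mu_{\lambda,1}$ vanishes on this truncation, and $\nu_\lambda(\phi_H)=-\int_0^1\!\int H_t\,\omega\,dt$. This completes the proof of Theorem~\ref{T:calabi}.

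Put $\rho=\nu_\Lambda-\nu_2$. The two values of $k$ differ by a constant, so in computing $\rho$ we may replace $\bar\mu$ by $\mu$. Take $\delta=\frac18$ and $B=(\Lambda-1)/2$. Lemma~\ref{L:values} gives
\[
 \rho(\phi_{H_B})=M(\Lambda,B)-M(2,B)\ge B/2-1-C_0 ,
\]
which is positive for large $\Lambda$.

It remains to show that $\rho(\phi_H)=0$ for autonomous $H$. By continuity we may assume that $H$ is a function of a generic Morse function and is constant near its critical levels. The Reeb graph is a cycle with trees attached. So $H$ is a sum of commuting functions: some supported in disks, and one of the form $h\circ p$ for a fibration $p:\TT\to S^1$. We have just seen that $\rho$ vanishes on the former. By additivity and continuity we may assume that $h$ is a narrow bump, symmetric about its center and constant near it. Then $H$ is supported in an annulus, and there are two cases.

If the annulus lifts to closed annuli in the cylinder, keep the lifts inside the band. On each of them the Hamiltonian is conjugate to a function of the height that vanishes on the polar disks of area $\Lambda$. On such a function $\mu_{\Lambda,1}$ and $\mu_{2,1}$ agree.

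Otherwise the annulus lifts to a fixed finite number of infinite strips. Cut each strip near the two ends of the band, and join the symmetric level lines by half-circles. The Hamiltonian on each truncated strip is conjugate to a function of the height. So $\mu_{\Lambda,1}$ and $\mu_{2,1}$ differ on it by at most $2\Lambda\max|h|$, independently of $m$.

In both cases $\rho(\phi_H)=0$, and Theorem~\ref{T:main} holds for the torus.

\subsection{Surfaces of genus zero}

On the sphere, a linear combination of the $\mu_{\lambda,s}$ that vanishes on functions of the height vanishes on all autonomous Hamiltonians. Indeed, up to a uniformly small error, such a Hamiltonian is a sum of commuting functions, each of which varies only over one edge of a Reeb tree. Each of them is conjugate to a function of the height.

On a function of the height, $\mu_{\lambda,s}-\mu_{\lambda+s,s}$ is the sum of the values on the two circles that bound polar disks of area $\lambda$. This does not depend on $s$, and so it gives us a relation.

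Fix integers $l>2C_0+8$ and $\lambda\ge16l^2$. Put
\[
 \lambda'=\lambda+l,\qquad\eta=\frac{\lambda-1}2,\qquad\eta'=\frac{\lambda'-1}2,\qquad\delta=\frac1{5\eta'} .
\]
Work on the spheres $S_m$ of area $A=m+2\lambda'$. For large $m$ and $0\le i<l$, choose $s_i\in[\lambda/4,\lambda/2]$ such that $(A-2\lambda-2i)/s_i$ is an integer. Define
\[
 \rho=\big(\mu_{\lambda,1}-\mu_{\lambda',1}\big)-\sum_{i=0}^{l-1}\big(\mu_{\lambda+i,s_i}-\mu_{\lambda+i+s_i,s_i}\big).
\]
This combination vanishes on functions of the height, constants included. So it defines a Hofer-Lipschitz homogeneous quasimorphism on $\Ham(S_m)$ that vanishes on autonomous maps.

Consider $\big(\rho(\chi_mH_\eta)-\rho(\chi_mH_{\eta'})\big)/m$, where the two eggbeaters have $B=\eta$ and $B=\eta'$. By Lemma~\ref{L:values}, the first bracket contributes in the limit
\begin{align*}
 M(\lambda,\eta)&+M(\lambda',\eta')-M(\lambda',\eta)-M(\lambda,\eta')\\
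 &\ge(\eta-\tfrac12)+(\eta'-\tfrac12)-\big((1+\delta)\eta+1\big)-\big(\eta+4\delta\eta'+C_0\big)\\
 &\ge l/2-3-C_0>1 .
\end{align*}
The sum has $2l$ terms, each defined by at most $4A/\lambda+1$ circles. Also $\int_0^1\max|H_\eta-H_{\eta'}|\,dt\le2l$. By (iii), the sum contributes in the limit at most $16l^2/\lambda\le1$ in absolute value. So for some $m$, the quasimorphism $\rho$ is non-zero on one of the two eggbeaters. After rescaling, this proves Theorem~\ref{T:main} for the sphere.

Finally, a surface of genus zero with boundary can be rescaled and embedded in $S_m$ so that its complement lies inside a polar disk. Both eggbeaters are then generated by Hamiltonians supported in its interior, and we restrict $\rho$. The proof of Theorem~\ref{T:main} is complete.

\section{Discussion}

Autonomous surface maps have zero topological entropy. The results of \cite{CM,Gru} therefore suggest a stronger statement, which we have not proved.

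\begin{qs}
Does every surface admit a non-zero Hofer-Lipschitz homogeneous quasimorphism that vanishes on all Hamiltonian diffeomorphisms of zero entropy?
\end{qs}

Our proofs of vanishing use the level sets of an autonomous Hamiltonian, and we do not know the values of $\rho$ on other maps of zero entropy.

The construction also relies on the smoothness of symmetric products, which is special to dimension two. It says nothing about the conjecture of \cite{PS16} in higher dimensions.

\begin{qs}
Is $\aut_N(\Sigma\times M)$ infinite for every $N$ when $\Sigma$ and $M$ are closed and symplectically aspherical?
\end{qs}

\end{document}
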